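\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\newcommand{\pro}[2]{\langle #1, #2 \rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ini}{in}
\newcommand{\0}{\mathbf{0}}
\newcommand{\1}{\mathbf{1}}

\title{On the successive minima in Ehrhart's volume conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ehrhart's volume conjecture is the analogue of Minkowski's first theorem for convex bodies with barycenter at the origin. Its inequality was recently proved by OpenAI, and its equality case by Liu.

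We prove the analogue of Minkowski's second theorem, conjectured by Henk, Henze and Hern\'andez Cifre, and determine when equality holds. The proof uses Laurent polynomials in characteristic two, and it gives a sharp bound on the volume of a cap without any assumption on the barycenter. We also treat bodies with several interior lattice points, and we prove a conjecture of Berg and Henk on the number of lattice points up to a factor $\sqrt{8n}$.
\end{abstract}

\maketitle

\section{Introduction}

Minkowski's two theorems bound the volume of a centrally symmetric convex body in terms of the lattice points in its dilates~\cite{GL87}. Here a \emph{convex body} $K\subseteq\R^n$ is a compact convex set with non-empty interior. If the origin $\0$ lies in $\inte K$, the \emph{successive minima} of $K$ are
\[
\lambda_i(K):=\min\{\lambda>0 \;:\; \lambda K\cap\Z^n \text{ contains $i$ linearly independent points}\}.
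\]
For $K=-K$, the first theorem says that $\lambda_1(K)^n\vol(K)\le 2^n$, and the second one sharpens this to $\lambda_1(K)\cdots\lambda_n(K)\vol(K)\le 2^n$. Let $e_1,\ldots,e_n$ be the standard basis, let $\1:=(1,\ldots,1)$, and put
\[
T_n:=(n+1)\conv(\0,e_1,\ldots,e_n)-\1 .
\]
This simplex has barycenter $\0$ and volume $(n+1)^n/n!$. All its successive minima equal one.

Ehrhart \cite{Ehr64} conjectured that $T_n$ has the largest volume among convex bodies whose barycenter is their only interior lattice point. Berman and Berndtsson \cite{BB17} proved the bound for a class of rational polytopes. Nill and Paffenholz \cite[Theorem~1.4]{NP14} obtained the bound and its equality case for bodies contained in the dual of a lattice polytope. In 2026 the general inequality was proved by OpenAI \cite{OAI26}, and the equality case by Liu \cite{Liu26}, both by complex-analytic methods. After rescaling, their results read as follows.

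\begin{theorem}[OpenAI '26, Liu '26]\label{known}
Let $K\subseteq\R^n$ be a convex body with barycenter $\0$. Then $\lambda_1(K)^n\vol(K)\le (n+1)^n/n!$, with equality only for the dilates of the images of $T_n$ under $\mathrm{GL}_n(\Z)$.
\end{theorem}

The counterpart of Minkowski's second theorem was proposed in \cite{HHH16}, see also \cite[Section~3]{AH23}.

\begin{conj}[Henk, Henze, Hern\'andez Cifre '16]\label{hhh}
Let $K\subseteq\R^n$ be a convex body with barycenter $\0$. Then
\[
\lambda_1(K)\cdots\lambda_n(K)\,\vol(K)\ \le\ \frac{(n+1)^n}{n!}.
\]
\end{conj}

In \cite{HHH16} this is verified for $n=2$ and for simplices, and it is shown in general with $4^n$ on the right, by applying Minkowski's second theorem to $K\cap(-K)$. The estimates of \cite{CHMT24,KL25} for $\vol(K\cap(-K))$ lower this to $(4-c)^n$ for some $c>0$ and large $n$. Our main result is the following.

\begin{theorem}\label{main}
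Conjecture~\ref{hhh} holds in every dimension. Equality is attained if and only if $K=c\,U(T_n)$ for some $c>0$ and $U\in\mathrm{GL}_n(\Z)$.
\end{theorem}

Theorem~\ref{known} is a consequence, and it is not used in the proof. The inequality comes from a statement in which the origin may be any interior point.

\begin{theorem}\label{cap}
Let $K\subseteq\R^n$ be a convex body with $\0\in\inte K$. Then there is a closed half-space $H$ with $\0$ on its boundary such that
\[
\lambda_1(K)\cdots\lambda_n(K)\,\vol(K\cap H)\ \le\ \frac{n^n}{n!}.
\]
\end{theorem}

Indeed, Gr\"unbaum's inequality \cite{Gru60} says that
\begin{equation}\label{gru}
\vol(K\cap H)\ \ge\ \Bigl(\frac n{n+1}\Bigr)^n\vol(K)
\end{equation}
whenever the closed half-space $H$ contains the barycenter of $K$. It also shows that Theorem~\ref{cap} is sharp for $T_n$.

Passing from a small cap to the whole body by \eqref{gru} is the argument of Klartag that appears in \cite{BB17,NP14}, and it is also used in \cite{HHH16}. In those papers the cap comes from the special shape of $K$. We find it by counting Laurent polynomials that vanish to high order at $\1$. This count is due to Fujita \cite{Fuj18} and was brought to Ehrhart's problem in \cite{OAI26}. The function $G$ that records it is a concave transform in the sense of \cite{BC11}. The new steps are to replace the analytic part of \cite{OAI26} by a Frobenius argument in the style of Fedder's criterion \cite{Fed83}, and to separate the successive minima by differential operators. The telescoping sum that reassembles them is modeled on Minkowski's proof of his second theorem.

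\smallskip

\textbf{Organization of the paper:} Theorem~\ref{cap} is proved in Section~2, and the equality case of Theorem~\ref{main} in Section~3. Section~4 extends the bound to arbitrary barycenters and to bodies with several interior lattice points. It also shows that a body whose barycenter is its only interior lattice point contains at most $4^n$ lattice points.

\section{Proof of Theorem~\ref{cap}}

Let $E_k$ be the span of $e_1,\ldots,e_k$, with $E_0=\{\0\}$, and write $\lambda_i=\lambda_i(K)$. Choose linearly independent lattice points $m_i\in\lambda_iK$. After a linear unimodular transformation, $m_1,\ldots,m_k$ span $E_k$ for each $k$. Then
\begin{equation}\label{flag}
\inte(\lambda_jK)\cap\Z^n\ \subseteq\ E_{j-1}\qquad\text{for } j=1,\ldots,n.
\end{equation}
To see this, let $i$ be minimal with $\lambda_i=\lambda_j$. A lattice point in $\inte(\lambda_jK)$ lies, together with $m_1,\ldots,m_{i-1}$, in $\lambda K$ for some $\lambda<\lambda_i$. So it belongs to $E_{i-1}$.

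In the rest of this section, $0<\lambda_1\le\cdots\le\lambda_n$ may be any numbers satisfying \eqref{flag}. Put $\lambda:=(\lambda_1,\ldots,\lambda_n)$, $\lambda_0:=0$, and
\[
\delta_k:=\lambda_{k+1}-\lambda_k,\qquad J:=\{k\in\{0,\ldots,n-1\} \;:\; \delta_k>0\}.
\]

Let $\F$ be an algebraically closed field of characteristic $2$. A Laurent polynomial $f=\sum_{m\in\Z^n}f_mz^m$ over $\F$ has support $\supp f:=\{m: f_m\ne0\}$. Substituting $z_i=1+u_i$ gives the power series
\[
f=\sum_{\alpha\in\Z^n_{\ge0}}c_\alpha(f)\,u^\alpha,\qquad
c_\alpha(f)=\sum_m f_m\binom m\alpha,\qquad \binom m\alpha:=\prod_i\binom{m_i}{\alpha_i}.
\]
We consider the weighted order of vanishing
\[
v(f):=\min\{\pro\lambda\alpha \;:\; c_\alpha(f)\neq0\},\qquad v(0):=\infty .
\]
It satisfies $v(fg)=v(f)+v(g)$, $v(f+g)\ge\min(v(f),v(g))$ and $v(z^m)=0$. The operator $D_\alpha f:=\sum_m f_m\binom m\alpha z^m$ does not enlarge supports. It equals $z^\alpha$ times the Hasse derivative $u^\beta\mapsto\binom\beta\alpha u^{\beta-\alpha}$, so
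\begin{equation}\label{hasse}
v(D_\alpha f)\ \ge\ v(f)-\pro\lambda\alpha .
\end{equation}

\begin{lemma}\label{frob}
Let $q$ be a power of $2$. If $\supp f\cap q\Z^n=\{\0\}$, then $v(f)\le(q-1)(\lambda_1+\cdots+\lambda_n)$.
\end{lemma}
\begin{proof}
Since $z_i^q-1=u_i^q$, the ring $\F[[u]]/(u_1^q,\ldots,u_n^q)$ is the group algebra of $\Z^n/q\Z^n$. In the image of $f$, the neutral element has coefficient $f_{\0}\ne0$. Hence $c_\alpha(f)\neq0$ for some $\alpha$ with all $\alpha_i\le q-1$.
\end{proof}

By a \emph{pointed cone} we mean a convex cone $M\subseteq\R^n$, not necessarily closed, with $M\cap(-M)=\{\0\}$.

\begin{definition}
For a pointed cone $M$ and $x\in K$, let $G_M(x)$ be the supremum of $v(f)/t$ over all pairs $(f,t)$ with
\[
t>0,\qquad f_{\0}=1,\qquad \supp f\subseteq M\cap t(K-x).
\]
We call these pairs the \emph{competitors} for $G_M(x)$.
\end{definition}

\begin{lemma}\label{basic}
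Let $M$ be a pointed cone and $x\in K$.
\begin{enumerate}
\item[(a)] $0\le G_M(x)\le(\lambda_1+\cdots+\lambda_n)\diam(M\cap(K-x))$.
\item[(b)] $G_M$ is concave on $K$.
\item[(c)] If $x+sm\in K$ for some $s>0$ and $\0\ne m\in M\cap\Z^n$, then $G_M(x)>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The lower bound comes from $f=1$. For a competitor $(f,t)$, a suitable monomial multiple of $f$ is a polynomial of degree at most $t\diam(M\cap(K-x))$ in each $z_i$, and hence in each $u_i$.

(b) Let $(f,t)$ and $(f',t')$ be competitors at $x$ and $x'$, and let $0<s<1$. For $T>0$ put $F:=f^{\lfloor Ts/t\rfloor}f'^{\lfloor T(1-s)/t'\rfloor}$. We have $F_{\0}=1$ because $M$ is pointed. As $K-x$ and $K-x'$ are convex and contain $\0$, the pair $(F,T)$ is a competitor at $sx+(1-s)x'$. Now let $T\to\infty$.

(c) Take the competitor $(1-z^m,1/s)$.
\end{proof}

An ordered basis $\xi_1,\ldots,\xi_n$ of linear functionals defines a translation-invariant total \emph{order} on $\R^n$: we set $x\succ\0$ if the first non-zero number among $\xi_1(x),\ldots,\xi_n(x)$ is positive. We call $\xi_1$ the \emph{leading functional}. The order is \emph{admissible} if $E_k$ is the common kernel of $\xi_1,\ldots,\xi_{n-k}$ for every $k\in J$. An example is given by the coordinates $x_n,\ldots,x_1$. For an admissible order and $k\in J\cup\{n\}$,
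\begin{equation}\label{convexsub}
\0\preceq x\preceq y\ \text{ and }\ y\in E_k\qquad\Longrightarrow\qquad x\in E_k .
\end{equation}
Fix an admissible order. For $k\in J$ we obtain pointed cones
\[
P:=\{x \;:\; x\succeq\0\},\qquad P_k:=P\cap E_k,\qquad P^k:=\{\0\}\cup(P\setminus E_k).
\]
We abbreviate $G:=G_P$.

\begin{lemma}\label{count}
For $s\ge0$ we have
\[
\vol\{x\in K \;:\; G(x)\le s\}\ \le\ \frac{s^n}{n!\,\lambda_1\cdots\lambda_n}.
\]
\end{lemma}
\begin{proof}
Denote the set on the left by $B$, and let $t>0$. Suppose that $f\ne0$ is supported in $tK$ and $v(f)>ts$. If $m$ is the smallest point of $\supp f$ in our order, then $(z^{-m}f/f_m,\,t)$ is a competitor for $G(m/t)$. Thus $m\notin tB$. So no non-zero $f$ supported in $tB$ solves the linear equations $c_\alpha(f)=0$ for $\pro\lambda\alpha\le ts$, and therefore
\[
\#(tB\cap\Z^n)\ \le\ \#\{\alpha\in\Z^n_{\ge0} \;:\; \pro\lambda\alpha\le ts\}.
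\]
The set $B$ is the complement in $K$ of a convex set, hence Jordan measurable. Divide by $t^n$ and let $t\to\infty$.
\end{proof}

The task is now to bound $G(\0)$. The next lemma removes from a competitor its non-constant terms in $E_k$, at a controlled cost.

\begin{lemma}\label{split}
For $k\in J$ and $x\in K$ we have $G(x)\le G_{P_k}(x)+G_{P^k}(x)$.
\end{lemma}
\begin{proof}
Let $(f,t)$ be a competitor for $G(x)$. Put $S:=P_k\cap t(K-x)\cap\Z^n$ and $d:=t\,G_{P_k}(x)$. By the definition of $G_{P_k}$, every Laurent polynomial $h$ supported in $S$ with $v(h)>d$ has $h_{\0}=0$. So, on the space of Laurent polynomials supported in $S$, the functional $h\mapsto h_{\0}$ is a linear combination $\sum r_\alpha c_\alpha$ over the $\alpha$ with $\pro\lambda\alpha\le d$. Evaluating on monomials, we find that $\sum r_\alpha\binom m\alpha$ equals $1$ for $m=\0$ and $0$ for all other $m\in S$.

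Consequently, $g:=\sum r_\alpha D_\alpha f$ satisfies $g_{\0}=1$ and $\supp g\subseteq P^k\cap t(K-x)$. By \eqref{hasse}, $v(f)\le d+v(g)\le t\,G_{P_k}(x)+t\,G_{P^k}(x)$.
\end{proof}

\begin{lemma}\label{key}
We have $\sum_{k\in J}\delta_k\,G_{P^k}(\0)\le\lambda_1+\cdots+\lambda_n$.
\end{lemma}
\begin{proof}
For each $k\in J$ let $(g_k,t_k)$ be a competitor for $G_{P^k}(\0)$. Let $0<\theta<1$, let $q$ be a power of $2$, and put
\[
F:=\prod_{k\in J}g_k^{a_k},\qquad a_k:=\lfloor\theta q\delta_k/t_k\rfloor .
\]
All factors are supported in $P$, so $F_{\0}=1$. We claim that $\supp F\cap q\Z^n=\{\0\}$.

Let $\0\neq m\in\supp F$. There are consecutive elements $l<r$ of $J\cup\{n\}$ with $m\in E_r\setminus E_l$, and then $\lambda_{l+1}=\lambda_r$. Write $m$ as a sum of points from the supports of the factors. Each summand lies between $\0$ and $m$ in our order, so it lies in $E_r$ by \eqref{convexsub}. Hence the factors $g_k$ with $k\ge r$ contribute only $\0$, and
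\[
m\ \in\ \sum_{k\in J,\;k<r}a_kt_kK\ \subseteq\ \theta q\lambda_rK\ \subseteq\ q\inte(\lambda_{l+1}K).
\]
If $m/q$ were a lattice point, then \eqref{flag} would give $m\in E_l$. This proves the claim.

Lemma~\ref{frob} now yields $\sum_k a_kv(g_k)\le q(\lambda_1+\cdots+\lambda_n)$. Divide by $q$, let $q\to\infty$ and $\theta\to1$, and take the supremum over the competitors.
\end{proof}

\begin{prop}\label{bound}
We have $G(\0)\le n$. If $G(\0)=n$, then $G_{P_k}(\0)=k$ and $G_{P^k}(\0)=n-k$ for all $k\in J$.
\end{prop}
\begin{proof}
We use induction on $n$. For $0<k\in J$, the body $K\cap E_k$ in $E_k$ satisfies \eqref{flag} with $\lambda_1,\ldots,\lambda_k$, and the restricted order is admissible. Hence $G_{P_k}(\0)\le k$. This is trivially true for $k=0$ as well. By Lemma~\ref{split},
\[
G_{P^k}(\0)\ \ge\ G(\0)-G_{P_k}(\0)\ \ge\ G(\0)-k\qquad\text{for all } k\in J.
\]
On the other hand, $\lambda_1+\cdots+\lambda_n=\sum_{k\in J}\delta_k(n-k)$, so Lemma~\ref{key} says that
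\[
\sum_{k\in J}\delta_k\bigl(G_{P^k}(\0)-(n-k)\bigr)\ \le\ 0 .
\]
Since the $\delta_k$ are positive, both assertions follow.
\end{proof}

We can now finish the proof of Theorem~\ref{cap}. As $G$ is concave and $\0\in\inte K$, there is a linear functional $\eta$ with
\begin{equation}\label{tangent}
G(x)\ \le\ L(x):=G(\0)+\eta(x)\qquad\text{for all } x\in K .
\end{equation}
Let $H:=\{x:\eta(x)\le0\}$, or any closed half-space with $\0$ on its boundary if $\eta=0$. By Proposition~\ref{bound}, $G\le n$ on $K\cap H$. Lemma~\ref{count} with $s=n$ gives the result. $\hfill\qed$

\section{Proof of Theorem~\ref{main}}

The inequality follows from Theorem~\ref{cap} and \eqref{gru}, and the bodies $c\,U(T_n)$ attain it. Assume now that $K$ has barycenter $\0$ and attains equality. We keep the notation of Section~2, with $\lambda_i=\lambda_i(K)$, and put $V:=\vol(K)$.

The plan of exhibiting $K$ as a pyramid in many directions and then applying Haj\'os's theorem is Liu's \cite{Liu26}. Here the pyramids come directly from the function $G$, and the additional point is to show that the successive minima coincide.

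\begin{lemma}\label{pyramid}
For every admissible order, $G(\0)=n$, and $G$ agrees on $\inte K$ with the affine function $L$ of \eqref{tangent}. There is an extreme point $a$ of $K$ such that $L(a)=0$ and $L=n+1$ at all other extreme points. The point $a$ maximizes the leading functional on $K$.
\end{lemma}
\begin{proof}
By assumption, the bound in Lemma~\ref{count} equals $V(s/(n+1))^n$. Since the barycenter is $\0$,
\begin{align*}
n\ \ge\ G(\0)\ &=\ \frac1V\int_KL\ \ge\ \frac1V\int_KG\ =\ \int_0^\infty\frac{\vol\{G>s\}}V\,ds\\
&\ge\ \int_0^{n+1}\Bigl(1-\Bigl(\frac s{n+1}\Bigr)^n\Bigr)ds\ =\ n .
\end{align*}
So equality holds throughout. As $G$ is continuous on $\inte K$, it agrees with $L$ there. Moreover, $L(K)=[0,n+1]$, and $K\cap\{L\le s\}$ has volume $V(s/(n+1))^n$ for $0\le s\le n+1$.

Choose $a\in K$ with $L(a)=0$. For $0<s\le n+1$, the body $a+\frac s{n+1}(K-a)$ is contained in $K\cap\{L\le s\}$ and has the same volume, so the two coincide. It follows that $K$ is the pyramid with apex $a$ over $K\cap\{L=n+1\}$.

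Suppose that $a$ does not maximize the leading functional $\xi_1$. Rational directions are dense, so $a+sm\in K$ for some $s>0$ and some $m\in\Z^n$ with $\xi_1(m)>0$. Lemma~\ref{basic}(c) gives $G(a)>0$, contradicting $G(a)\le L(a)=0$.
\end{proof}

We call $a$ the \emph{apex} of the order. Note that it determines $L$.

\begin{lemma}\label{equal}
We have $\lambda_1=\cdots=\lambda_n$.
\end{lemma}
\begin{proof}
Otherwise, let $k$ be the smallest positive element of $J$. For an admissible order, the function $G_{P_k}+G_{P^k}-L$ is concave. It is non-negative on $\inte K$ by Lemmas~\ref{split} and~\ref{pyramid}, and it vanishes at $\0$ by Proposition~\ref{bound}. Hence
\begin{equation}\label{sum}
L=G_{P_k}+G_{P^k}\qquad\text{on }\inte K .
\end{equation}
Let $\sigma\in\{+,-\}$, and let $\tau$ be any order on $E_k$. The functionals $\sigma x_n,\ldots,\sigma x_{k+1}$, followed by those of $\tau$, define an admissible order. Denote its affine function by $L_{\sigma,\tau}$ and its apex by $a_{\sigma,\tau}$. The cone $P^k$ depends only on $\sigma$. The cone $P_k$ depends only on $\tau$, and we write $\gamma_\tau:=G_{P_k}$. For two orders $\tau,\tau'$ on $E_k$, equation \eqref{sum} gives
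\[
L_{+,\tau}-L_{+,\tau'}\ =\ \gamma_\tau-\gamma_{\tau'}\ =\ L_{-,\tau}-L_{-,\tau'}\qquad\text{on }\inte K .
\]
The outer terms are affine, so they agree everywhere. We evaluate them at $a_{+,\tau}$. This extreme point maximizes $x_n$ on $K$, whereas $a_{-,\tau}$ and $a_{-,\tau'}$ minimize $x_n$. So the right side is $(n+1)-(n+1)=0$. Thus $L_{+,\tau'}(a_{+,\tau})=0$, which means that $a_{+,\tau'}=a_{+,\tau}$. We conclude that $L_{+,\tau}=L_{+,\tau'}$, and so $\gamma_\tau=\gamma_{\tau'}$ on $\inte K$.

Now let $b$ be a point of $K\cap E_k$ farthest from $\0$. Choose $\tau$ and $\tau'$ with leading functionals $\pro b\cdot$ and $-\pro b\cdot$. For $0<\varepsilon<1$ put $x_\varepsilon:=(1-\varepsilon)b\in\inte K$. The cap $\{y\in K\cap E_k:\pro by\ge\pro b{x_\varepsilon}\}$ shrinks to $b$ as $\varepsilon\to0$. So $\gamma_\tau(x_\varepsilon)\to0$ by Lemma~\ref{basic}(a). On the other hand, Lemma~\ref{basic}(c), applied to a rational direction in $E_k$ close to $-b$, gives $\gamma_{\tau'}(b)>0$. By concavity, $\gamma_{\tau'}(x_\varepsilon)\ge(1-\varepsilon)\gamma_{\tau'}(b)$. This contradicts $\gamma_\tau(x_\varepsilon)=\gamma_{\tau'}(x_\varepsilon)$.
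\end{proof}

After rescaling $K$, all $\lambda_i$ equal one. Every order is now admissible, so every exposed point of $K$ is an apex. If $a_0,\ldots,a_r$ are distinct apices, then the associated affine function $1-L_i/(n+1)$ equals one at $a_i$ and vanishes at the other $a_j$. So these points are affinely independent. A convex body is the closed convex hull of its exposed points, and hence $K$ is a simplex.

Let $W:=\{x\in\R^{n+1}:\sum x_i=0\}$ and $A_n:=W\cap\Z^{n+1}$. A linear isomorphism maps $K$ onto $\Sigma:=\{x\in W: x_i\ge-1\text{ for all } i\}$ and $\Z^n$ onto some lattice $\Lambda$. Deleting a coordinate identifies $(\Sigma,A_n)$ with $(T_n,\Z^n)$. Since $V=\vol(T_n)$, the lattices $\Lambda$ and $A_n$ have the same determinant. It remains to apply the following result of Liu \cite{Liu26}. We include a proof, which like his rests on Haj\'os's theorem.

\begin{lemma}
Let $\Lambda\subseteq W$ be a lattice with the same determinant as $A_n$ and with no non-zero point in the relative interior of $\Sigma$. Then $\Lambda=A_n$.
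\end{lemma}
\begin{proof}
Haj\'os's theorem \cite{Haj41} concerns lattices of determinant one in $\R^n$ that have no non-zero point in $(-1,1)^n$. It says that, after a permutation of the coordinates, such a lattice has a triangular basis matrix with ones on the diagonal. In particular, some coordinate maps the lattice onto $\Z$.

The case $n=1$ of the lemma is clear. Let $n\ge2$ and fix an index $j$. If $x\in\Lambda$ has $|x_i|<1$ for all $i\ne j$, then $x$ or $-x$ lies in the relative interior of $\Sigma$, so $x=\0$. Haj\'os's theorem, applied after deleting $x_j$, gives an index $i\ne j$ with $x_i(\Lambda)=\Z$. Then $\Lambda$ and $A_n$ meet $\{x_i=0\}$ in lattices of the same determinant, and these coincide by induction. Repeating the argument with $i$ in place of $j$ gives a second index $i'\neq i$ with the same property. As $n\ge2$, the sublattices $A_n\cap\{x_i=0\}$ and $A_n\cap\{x_{i'}=0\}$ generate $A_n$. Thus $A_n\subseteq\Lambda$, and the determinants force equality.
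\end{proof}

This completes the proof of Theorem~\ref{main}. $\hfill\qed$

\section{Arbitrary barycenters and numbers of lattice points}

Let $K$ be a convex body with $\0\in\inte K$ and barycenter $b_K$. We recall the invariant $R(K)$ used in \cite[Section~3]{NP14}, which for the polytope of a toric Fano manifold is the greatest lower bound on the Ricci curvature. If $b_K=\0$, then $R(K):=1$. Otherwise $R(K):=|x_K|/|x_K-b_K|$, where $x_K$ is the boundary point of $K$ on the ray spanned by $-b_K$. The reduction in \cite[Section~3]{NP14} extends to successive minima.

\begin{corollary}
Every convex body $K\subseteq\R^n$ with $\0\in\inte K$ satisfies
\[
\lambda_1(K)\cdots\lambda_n(K)\,\vol(K)\ \le\ \frac{(n+1)^n}{n!\,R(K)^n},
\]
with equality exactly for the bodies $c\,U(T_n)$ of Theorem~\ref{main}.
\end{corollary}
\begin{proof}
We may assume $r:=R(K)<1$. The body $K':=r(K-b_K)=rK+(1-r)x_K$ has barycenter $\0$ and lies in $K$. So $\lambda_i(K)\le\lambda_i(K')$, and Theorem~\ref{main} gives the bound. In the case of equality we could normalize to $K'=T_n$ and $\lambda_1(K)=1$. Each facet of $T_n$ has a lattice point in its relative interior, so this would force $K=K'$, which is impossible for $r<1$.
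\end{proof}

Van der Corput extended Minkowski's first theorem to symmetric bodies with several interior lattice points \cite{GL87}. The same extension holds here.

\begin{theorem}
Let $K\subseteq\R^n$ be a convex body with $\0\in\inte K$ and with $N$ interior lattice points. Then $\vol(K\cap H)\le\lceil N/2\rceil\,n^n/n!$ for some closed half-space $H$ with $\0$ on its boundary. If $\0$ is the barycenter, then
\[
\vol(K)\ \le\ \Bigl\lceil\frac N2\Bigr\rceil\frac{(n+1)^n}{n!}.
\]
\end{theorem}
\begin{proof}
Fix an order. After reversing it if necessary, $S:=P\cap\inte K\cap\Z^n$ has $r\le\lceil N/2\rceil$ elements. Distinct monomials are linearly independent functions on $(\F^*)^n$. So there are points $p_1,\ldots,p_r\in(\F^*)^n$ for which the matrix $(p_j^m)_{j,\,m\in S}$ is invertible. Define $G$ as before, but let $v(f)$ be the smallest of the ordinary vanishing orders of $f$ at these points. We still have $v(fg)\ge v(f)+v(g)$ and $v(z^mf)=v(f)$, so $G$ is bounded and concave. The condition $v(f)>ts$ consists of $r$ times as many linear equations as for one point. Thus the proof of Lemma~\ref{count} gives $\vol\{G\le s\}\le rs^n/n!$.

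Let $(f,t)$ be a competitor for $G(\0)$, and put $F:=f^{\lfloor\theta q/t\rfloor}$ with $0<\theta<1$ and $q$ a power of $2$. Then $F_{\0}=1$ and $\supp F\cap q\Z^n\subseteq qS$. Suppose that $v(F)>n(q-1)$. Then, for each $j$, the polynomial $F$ lies in the ideal generated by the elements $(z_i-p_{j,i})^q=z_i^q-p_{j,i}^q$. The quotient ring has the basis $z^\beta$, $0\le\beta_i<q$, and the coefficient of $1$ in the image of $F$ is
\[
\sum_{m\in S}F_{qm}\,(p_j^m)^q=0 .
\]
This linear system has determinant $\det(p_j^m)^q\ne0$, contradicting $F_{\0}=1$. Letting $q\to\infty$ and $\theta\to1$, we get $G(\0)\le n$. We conclude by \eqref{tangent} and \eqref{gru}.
\end{proof}

Finally, we count all lattice points. Let $K$ have barycenter $\0$ and no other interior lattice point, and let $t\ge1$. Berg and Henk \cite{BH16} conjectured that
\begin{equation}\label{bh}
\#(tK\cap\Z^n)\ \le\ \binom{n+\lceil(n+1)t\rceil}{n},
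\end{equation}
which is attained by $T_n$ for integral $t$. For general $K$ they proved the bound $(4t+2)^n$. We do not prove \eqref{bh}, but we obtain its exponential order.

\begin{theorem}\label{points}
Let $K\subseteq\R^n$ be a convex body with barycenter $\0$ and no other interior lattice point. For every real $t\ge1$,
\[
\#(tK\cap\Z^n)\ \le\ \Bigl(\frac{(1+t)^{1+t}}{t^t}\Bigr)^n .
\]
In particular, $K$ contains at most $4^n$ lattice points.
\end{theorem}

Put $\varphi(t):=(1+t)\log(1+t)-t\log t$. The standard estimate $\binom{n+l}n\ge e^{n\varphi(l/n)}/\sqrt{8n}$ shows that this bound is at most $\sqrt{8n}$ times the one in \eqref{bh}. We need a lemma, whose proof cuts two sets by parallel hyperplanes as in the Hadwiger--Ohmann proof of the Brunn--Minkowski inequality.

\begin{lemma}\label{orthant}
Let $\Omega\subseteq\R^n_{\ge0}$ be a convex body whose barycenter has coordinate sum at most $n$. Then $\#(t\Omega\cap\Z^n)\le e^{n\varphi(t)}$ for $t\ge1$.
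\end{lemma}
\begin{proof}
Put $\beta:=\log(1+1/t)$ and $\kappa:=\varphi(t)-2t\beta$. We first check that
\begin{equation}\label{calc}
\kappa\ge0\qquad\text{and}\qquad\varphi(x)\le2\beta\sqrt{tx}+\kappa\quad\text{for } x\ge0 .
\end{equation}
The function $\psi(u):=\varphi(u^2)$ has $\psi''(u)=-2\log(1-s)-4s$, where $s=1/(1+u^2)$. So $\psi$ is convex on $[0,u_0]$ and concave on $[u_0,\infty)$ for some $u_0<1$. Its tangent at $\sqrt t$ is $2\beta\sqrt t\,u+\kappa$. The intercept $\kappa$ vanishes for $t=1$, and it increases with $t$ by concavity. Hence the tangent lies above $\psi$ at $0$ and on $[u_0,\infty)$, and therefore everywhere.

For a convex body $C$ with outer unit normal $\nu$ and a finite non-empty set $S\subseteq\Z^n$, put
\[
A(C,S):=\int_{\partial C}\max_{x\in S}\pro x\nu .
\]
Let $I$ be a set of indices such that the coordinates in $I$ are non-negative on $C$ and the other coordinates are constant on $S$. Let $Y$ be a uniformly distributed point of $C$. We show by induction on $\#S$ that
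\begin{equation}\label{ind}
\log\#S\ \le\ \beta\,\frac{A(C,S)}{\vol(C)}+t\beta\sum_{i\in I}\mathbb{E}Y_i+\kappa\,\#I .
\end{equation}
If $\#S=1$, then $A(C,S)=0$ and \eqref{ind} is clear. Otherwise choose $i\in I$ such that $x_i$ is not constant on $S$. Let $S_0$ be the part of $S$ where $x_i$ is minimal, let $S_1:=S\setminus S_0$, and let $p:=\#S_0/\#S$. Denote the density of $Y_i$ by $\rho$, and put $\Phi(y):=\Pr(Y_i>y)$. Choose $c$ with $\Phi(c)=1-p$, and cut $C$ into $C_0:=C\cap\{y_i\le c\}$ and $C_1:=C\cap\{y_i\ge c\}$. The common face of $C_0$ and $C_1$ has area $\rho(c)\vol(C)$. Since $x_i$ is larger by at least one on $S_1$ than on $S_0$,
\[
A(C_0,S_0)+A(C_1,S_1)\ \le\ A(C,S)-\rho(c)\vol(C).
\]
Apply \eqref{ind} to $(C_0,S_0,I\setminus\{i\})$ and to $(C_1-ce_i,S_1,I)$, and add the results with weights $p$ and $1-p$. We have $\mathbb{E}\max(Y_i-c,0)=\mathbb{E}Y_i-\int_0^c\Phi$ and
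\[
\log\#S=p\log\#S_0+(1-p)\log\#S_1+p\,\varphi\Bigl(\frac{1-p}p\Bigr).
\]
So it suffices to show that
\[
p\,\varphi\Bigl(\frac{1-p}p\Bigr)\ \le\ \beta\rho(c)+t\beta\int_0^c\Phi+\kappa p .
\]
By the Brunn--Minkowski inequality $\Phi$ is log-concave, so $\rho/\Phi$ is non-decreasing on $[0,c]$. Thus $p=\int_0^c\rho\le\frac{\rho(c)}{1-p}\int_0^c\Phi$. By the inequality of arithmetic and geometric means, the right side above is at least $2\beta\sqrt{tp(1-p)}+\kappa p$. Now \eqref{calc} with $x=(1-p)/p$ completes the induction.

For $C=\Omega$ and $S=t\Omega\cap\Z^n$ we have $A(C,S)\le tn\vol(\Omega)$. So \eqref{ind} gives $\log\#S\le n(2t\beta+\kappa)=n\varphi(t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{points}]
We apply Section~2 with $\lambda=\1$, which satisfies \eqref{flag}. For $f\ne0$, let $\ini(f)$ be the first $\alpha$ with $c_\alpha(f)\ne0$ in the graded lexicographic order. Then $\ini(fg)=\ini(f)+\ini(g)$ and $\pro\1{\ini(f)}=v(f)$. On a finite-dimensional space of Laurent polynomials, the number of values of $\ini$ equals the dimension. For $q\ge0$ put
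\[
\Gamma_q:=\{\ini(f) \;:\; f\ne0,\ \supp f\subseteq qK\},\qquad\text{so that}\quad\#\Gamma_q=\#(qK\cap\Z^n).
\]
For integral $q$ these sets form a graded semigroup. Its Okounkov body $\Omega\subseteq\R^n_{\ge0}$ is the closed convex hull of the sets $\Gamma_q/q$, $q=1,2,\ldots$. We have $\Gamma_0=\{\0\}$, the sets $\Gamma_q/q$ are uniformly bounded, and $\0,e_1,\ldots,e_n\in\Gamma_q$ for all large $q$. Under these conditions, \cite[Proposition~2.1]{LM09} states that $\#\Gamma_q/q^n\to\vol(\Omega)$. As $\Gamma_q\subseteq q\Omega\cap\Z^n$, the sets $\Gamma_q/q$ become equidistributed in $\Omega$.

For $s\ge0$, the number of $\alpha\in\Gamma_q$ with $\pro\1\alpha>qs$ is the dimension of the space of all $f$ supported in $qK$ with $v(f)>qs$. By the proof of Lemma~\ref{count}, each non-zero such $f$ has a point $m$ with $G(m/q)>s$ in its support. So this dimension is at most the number of such $m\in qK\cap\Z^n$. Integrating over $s$ and using \eqref{tangent}, we get
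\[
\sum_{\alpha\in\Gamma_q}\pro\1{\alpha/q}\ \le\ \sum_{m\in qK\cap\Z^n}G(m/q)\ \le\ \sum_{m\in qK\cap\Z^n}L(m/q).
\]
Divide by $\#\Gamma_q$ and let $q\to\infty$. Since $K$ has barycenter $\0$, the barycenter of $\Omega$ has coordinate sum at most $G(\0)\le n$. Finally, $j\Gamma_t\subseteq\Gamma_{\lceil jt\rceil}$ for all positive integers $j$, so $\Gamma_t\subseteq t\Omega$. Lemma~\ref{orthant} finishes the proof.
\end{proof}

\begin{thebibliography}{CHMT24}

\bibitem[AH23]{AH23} I.~Aliev and M.~Henk, \emph{Minkowski's successive minima in convex and discrete geometry}, arXiv:2304.00120 (2023).

\bibitem[BB17]{BB17} R.~J. Berman and B.~Berndtsson, \emph{The volume of K\"ahler--Einstein Fano varieties and convex bodies}, J. Reine Angew. Math. \textbf{723} (2017), 127--152.

\bibitem[BC11]{BC11} S.~Boucksom and H.~Chen, \emph{Okounkov bodies of filtered linear series}, Compos. Math. \textbf{147} (2011), 1205--1229.

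\bibitem[BH16]{BH16} S.~L. Berg and M.~Henk, \emph{Lattice point inequalities for centered convex bodies}, SIAM J. Discrete Math. \textbf{30} (2016), 1148--1158.

\bibitem[CHMT24]{CHMT24} M.~Campos, P.~van Hintum, R.~Morris and M.~Tiba, \emph{Towards Hadwiger's conjecture via Bourgain slicing}, Int. Math. Res. Not. (2024); arXiv:2206.11227.

\bibitem[Ehr64]{Ehr64} E.~Ehrhart, \emph{Une g\'en\'eralisation probable du th\'eor\`eme fondamental de Minkowski}, C. R. Acad. Sci. Paris \textbf{258} (1964), 4885--4887.

\bibitem[Fed83]{Fed83} R.~Fedder, \emph{$F$-purity and rational singularity}, Trans. Amer. Math. Soc. \textbf{278} (1983), 461--480.

\bibitem[Fuj18]{Fuj18} K.~Fujita, \emph{Optimal bounds for the volumes of K\"ahler--Einstein Fano manifolds}, Amer. J. Math. \textbf{140} (2018), 391--414.

\bibitem[GL87]{GL87} P.~M. Gruber and C.~G. Lekkerkerker, \emph{Geometry of numbers}, 2nd ed., North-Holland, 1987.

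\bibitem[Gr\"u60]{Gru60} B.~Gr\"unbaum, \emph{Partitions of mass-distributions and of convex bodies by hyperplanes}, Pacific J. Math. \textbf{10} (1960), 1257--1261.

\bibitem[Haj41]{Haj41} G.~Haj\'os, \emph{\"Uber einfache und mehrfache Bedeckung des $n$-dimensionalen Raumes mit einem W\"urfelgitter}, Math. Z. \textbf{47} (1941), 427--467.

\bibitem[HHH16]{HHH16} M.~Henk, M.~Henze and M.~A. Hern\'andez Cifre, \emph{On extensions of Minkowski's theorem on successive minima}, Forum Math. \textbf{28} (2016), 311--325.

\bibitem[KL25]{KL25} B.~Klartag and J.~Lehec, \emph{Affirmative resolution of Bourgain's slicing problem using Guan's bound}, Geom. Funct. Anal. \textbf{35} (2025).

\bibitem[Liu26]{Liu26} J.~Liu, \emph{The equality case of Ehrhart's volume conjecture}, arXiv:2608.01040 (2026).

\bibitem[LM09]{LM09} R.~Lazarsfeld and M.~Musta\c{t}\u{a}, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009), 783--835.

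\bibitem[NP14]{NP14} B.~Nill and A.~Paffenholz, \emph{On the equality case in Ehrhart's volume conjecture}, Adv. Geom. \textbf{14} (2014), 579--586.

\bibitem[OAI26]{OAI26} OpenAI, \emph{The sharp inequality in Ehrhart's volume conjecture}, Chapter~8 of \emph{Ten advances in mathematics and theoretical computer science}, 2026.

\end{thebibliography}

\end{document}
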